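\documentclass[amsmath,amssymb]{revtex4}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\rd}{\partial}
\newcommand{\one}{{\bf 1}}
\newcommand{\Kb}{\overline K}

\begin{document}
\title{Fubini vacua as the universal de Sitter attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fubini vacuum of the four-dimensional critical scalar theory with coupling $g$
describes de~Sitter space with cosmological constant $\Lambda=3g/2$. We prove that every
smooth solution of the theory which is bounded below approaches a Fubini vacuum at every
point where it diverges. The background is any globally hyperbolic, conformally flat
space-time, and no symmetry, smallness or monotonicity of the data is assumed. The blow-up
surface is shown to be smooth and spacelike, so it has no characteristic points. For
every observer who ends on it, the full Einstein equation follows asymptotically from its
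trace, and the horizon entropy tends to $24\pi^2/\Lambda$. In Minkowski space-time, each
ray of compactly supported data with nonnegative free evolution is shown to contain
exactly one threshold between dispersion and blow-up. The threshold solution also tends
to a Fubini vacuum.
\end{abstract}

\maketitle

\section{Introduction}
Supernova observations \cite{SN} indicate that the expansion of the universe is
accelerating, and de~Sitter space is the simplest model of such an expansion. A de~Sitter
solution is relevant to cosmology only if it is reached from inhomogeneous initial
conditions. According to the cosmic no-hair conjecture \cite{GH} this happens inside the
horizon of each observer. The classical theorems on the conjecture assume homogeneity
\cite{Wald} or data close to those of de~Sitter space \cite{Friedrich}.

Loran \cite{Loran} proposed to obtain de~Sitter space from the vacuum that Fubini
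\cite{Fubini} had found in the critical, or conformally invariant, scalar theory. For
conformally flat metrics in four dimensions the Einstein-Hilbert action reduces to that
theory. Loran showed that Fubini's solution satisfies the full Einstein equation, with
$\Lambda$ fixed by the scalar coupling. He also compared an entropy of this solution with
that of de~Sitter space and argued that it is metastable. The scalar equation, however,
is only the trace of the Einstein equation. Its general solution contains two free
functions, while the Fubini vacua form a five-parameter family. Our purpose is to extend
the de~Sitter description, with the same $\Lambda$, to the late-time behaviour of every
positive solution that diverges.

Mathematically this is the blow-up problem for the focusing cubic wave equation. The
homogeneous solution $\phi\propto1/|t|$ is known in cosmology as an attractor
\cite{pseudo}. Its nonlinear stability is proved in \cite{BD}, and Kadar and Li \cite{KL}
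proved that nearby data blow up on a smooth spacelike surface. For large data,
Caffarelli and Friedman \cite{CF} obtained a $C^1$ spacelike surface under conditions on
the data which make the solution monotone in a cone wider than the light cone. Merle and
Zaag determined the blow-up rate \cite{MZrate}. In one space dimension they proved that
nonnegative solutions have no characteristic points, that is, no points at which the
blow-up surface is tangent to the past light cone \cite{MZchar}. Their results on
profiles in higher dimensions without symmetry concern subconformal powers and assume
closeness to a known profile \cite{MZstab}. The survey \cite{Zaag} describes the present
state of the problem, including the degeneration of the usual dissipation at the
conformal power. We obtain the conclusions of \cite{CF} and \cite{KL} on the profile and
the surface from a lower bound on the field alone.

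The paper is arranged as follows. Section \ref{fubini} recalls the Fubini vacua and states
the main result. In section \ref{rigid} we show that the nonzero scaling limits of a
solution are Fubini vacua. In section \ref{attractor} we exclude unbounded boosts, complete
the proof, and obtain the cosmological constant and the entropy. Section \ref{threshold}
treats the threshold of blow-up in Minkowski space-time, and section \ref{conclusion}
summarizes the results. The scale-invariant bounds are proved in appendix \ref{bounds}
and the regularity up to the light cone in appendix \ref{regularity}. Appendix
\ref{development} collects standard facts about the Cauchy problem.

\section{Fubini vacua and the critical scalar theory}\label{fubini}
In this section we fix the setting and state the result. Let $({\cal M},\gamma)$ be a
smooth, globally hyperbolic, locally conformally flat space-time of signature
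$(-,+,+,+)$. The critical scalar theory has the equation of motion
\be
\Box_\gamma\phi-\frac16R_\gamma\,\phi+g\phi^3=0,\qquad g>0 .
\label{eom}
\ee
Where $\phi>0$, this says that $\hat g=\phi^2\gamma$ has scalar curvature $6g$. It is
therefore the trace of the Einstein equation for $\hat g$, with arbitrary traceless
matter and with \cite{Loran}
\be
\Lambda=3H^2=\frac32\,g .
\label{Lambda}
\ee
In a flat chart $X=(t,x)$, where $\gamma=\Theta^2\eta$, the field $u=H\Theta\phi$ satisfies
\be
Pu\equiv(\rd_t^2-\Delta)u=2u^3,\qquad \hat g=H^{-2}u^2\eta .
\label{nlw}
\ee
The Fubini vacua are the solutions
\be
u=\frac1{\alpha+n\cdot X+\alpha' X\cdot X},\qquad n\cdot n-4\alpha\alpha'=-1,
\ee
where the dot is the Minkowski product. They are conformal images of Fubini's
$2\beta/(\beta^2+X\cdot X)$, and for each of them $\hat g$ is the de~Sitter metric of
radius $1/H$. We shall need those invariant under dilatations,
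\be
u_n(X)=\frac1{n\cdot X},\qquad n\cdot n=-1,\quad n^0>0 .
\label{un}
\ee

Take smooth data for (\ref{eom}) on a smooth spacelike Cauchy surface $S$. Let
$\Omega\subset J^+(S)$ be the largest relatively open past set on which a smooth solution
exists, and let $\Sigma$ be its future boundary in ${\cal M}$. We write $r=|x|$ and
$K=\{t<-r\}$. The main result is the following.

\medskip
{\em Suppose that $\phi$ is bounded below on the intersection of $\Omega$ with each
compact subset of ${\cal M}$. Then $\Sigma$, if it is not empty, is a smooth spacelike
hypersurface. In a flat chart centred at any point $z\in\Sigma$,
\be
\rho\,u(\rho X)\longrightarrow u_n(X)\qquad\mbox{as }\rho\to0,
\label{main}
\ee
with all derivatives, uniformly on compact subsets of $\Kb\setminus\{0\}$. Here $n$ is the
future unit normal of $\Sigma$ at $z$.}
\medskip

The hypothesis holds whenever $\phi>0$, that is, whenever the solution describes a
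metric. It cannot be dropped, since odd solutions depending on one space coordinate
develop characteristic points when they blow up \cite{MZchar}. There are also
self-similar solutions which change sign in $K$ \cite{BBMW}. The Einstein static
universe, $\phi=g^{-1/2}$ on ${\bf R}\times S^3$, is a positive solution with empty
$\Sigma$.

We call $z\in\Sigma$ a {\em first point} if the rest of $J^-(z)\cap J^+(S)$ lies in
$\Omega$. Every point of $J^+(S)\setminus\Omega$ has a first point in its causal past, and
$\phi$ is unbounded in the past of every point of $\Sigma$; see appendix
\ref{development}. We analyze a first point $z$, using the lower bound only in $I^-(z)$.
It will follow that all points of $\Sigma$ are first points.

\section{Fubini vacua as the non-radiating solutions}\label{rigid}
In this section we magnify the solution about a first point, allowing arbitrary boosts,
and show that every limit is either $0$ or some $u_n$. The reason is that the limits emit
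no radiation through the light cone. The general strategy of a monotonicity formula
followed by a classification of limits is that of Giga and Kohn \cite{GK}.

Put the first point at the origin and define
\be
p=|t|-r,\quad q=|t|+r,\quad \tau=\sqrt{pq},\quad X_0=(-1,0),\quad
\ell_\omega=(1,\omega),\quad\omega\in S^2 .
\ee
Norms of vectors and matrices are Euclidean, and $\xi\cdot\rd=\xi^\mu\rd_\mu$. The
positive constants $c,C$ may depend on the solution.

After a dilatation, $u$ is smooth near $\Kb\cap\{t\ge-2\}\setminus\{0\}$. Multiply it by a
smooth function of $t$ equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$, and call the
product $u$ again. Then $Pu=2u^3+j$ on $\Kb\setminus\{0\}$, where $j$ is smooth and
supported in $-2\le t\le-1$. Kirchhoff's formula gives
\be
u=b+G(2u^3),\qquad
GF(X)=\frac1{4\pi}\int_0^\infty\!\!\int_{S^2}F(X-\lambda\ell_\omega)\,
\lambda\,d\omega\,d\lambda ,
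\label{kirchhoff}
\ee
where $b=Gj$ and all its derivatives are bounded. The operator $G$ preserves positivity,
commutes with translations, and satisfies
\be
G|t|^{-k-2}=\frac{|t|^{-k}}{k(k+1)}\quad(k>0),\qquad
G^2F(X)=\frac1{8\pi}\int_{J^-(X)}F\,d^4Y .
\label{Gfacts}
\ee

\subsection{The flux through a light cone}
For $X\in\Kb$ set $f_X(\lambda,\omega)=\lambda u(X-\lambda\ell_\omega)$. We claim that
\be
{\cal F}(X)\equiv\int_0^\infty\!\!\int_{S^2}(\rd_\lambda f_X)^2\,
\lambda\,d\omega\,d\lambda\le E_0 ,
\label{flux}
\ee
with $E_0$ independent of $X$. Write $Y=X+\lambda(-1,y)$, $\lambda=e^{-\sigma}$ and
$w(\sigma,y)=\lambda u(Y)$, where $|y|\le1$. Then
\be
w_{\sigma\sigma}+3w_\sigma+2y\cdot\nabla w_\sigma-{\cal L}w+2w-2w^3=\lambda^3j,\qquad
{\cal L}w={\rm div}\left(\nabla w-(y\cdot\nabla w)y\right).
\label{sim}
\ee
Multiplication by $w_\sigma$ gives the identity of Merle and Zaag \cite{MZrate},
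\be
\frac{d{\cal E}}{d\sigma}=-\int_{|y|=1}w_\sigma^2+\int_{|y|<1}\lambda^3j\,w_\sigma,\qquad
{\cal E}=\frac12\int_{|y|<1}\left(w_\sigma^2+|\nabla w|^2-(y\cdot\nabla w)^2+2w^2-w^4\right).
\label{lyap}
\ee
If $X\ne0$, then ${\cal E}$ vanishes for large $\lambda$ and tends to zero as
$\lambda\to0$. Hence
\be
{\cal F}(X)=-\int_{J^-(X)}j\,\left(u+(Y-X)\cdot\rd u\right)d^4Y ,
\ee
which is bounded uniformly in $X$. Fatou's lemma gives (\ref{flux}) at $X=0$.

A {\em frame} is a linear map $A=\rho B$, where $\rho>0$ and $B$ is a proper orthochronous
Lorentz transformation. The field in this frame is $u_A(Y)=\rho\,u(AY)$, and it satisfies
$u_A=b_A+G(2u_A^3)$. Under a Lorentz transformation, $\lambda$ and $f$ are multiplied by
the same function $a(\omega)$, and $d\omega$ is multiplied by $a^{-2}$. The measure
$(\rd_\lambda f)^2\lambda\,d\omega\,d\lambda$ is therefore invariant, as it is under
dilatations. Thus (\ref{flux}) holds in every frame with the same $E_0$. For $X\in K$ let
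$A_X$ be a frame with $A_XX_0=X$. Then
\be
u_{A_X}(X_0)=\tau u(X),\qquad \|A_X\|=q(X),\qquad \|A_X^{-1}\|=1/p(X).
\ee

In appendix \ref{bounds} we deduce from (\ref{flux}) that, uniformly over all frames,
\be
|u_A(X_0)|+|\rd u_A(X_0)|\le M,
\label{E1}
\ee
\be
r^2\int_{S^2}u_A(t,r\omega)^2\,d\omega\le C\left(1+\log_+\frac rp\right).
\label{E2}
\ee
Identify $K$ with ${\bf R}\times{\bf H}^3$ by $X\mapsto(\log\tau,X/\tau)$, so that frames
act as isometries of the Riemannian product metric. Then (\ref{E1}) says that $\tau u$ is
bounded and Lipschitz for this invariant metric.

These bounds control the distant part of the integral (\ref{kirchhoff}). Call a weight
$W>0$ {\em admissible} if $\tau^{1/2}W$ does not decrease along future causal directions.
We shall use $\tau^{-1/2}$, $\tau^{-1}$ and $(\tau|t|)^{-1/2}$. On the light cone of $X_0$
one has $\tau^2=1+2\lambda$. Working in the frame $A_X$, with $f=f_{X_0}$, we get
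\be
\frac{G(u^2W)(X)}{W(X)}\le\frac1{4\pi}\int_0^\infty\!\!\int_{S^2}
\frac{f^2}{(1+2\lambda)^{1/4}}\,d\omega\,\frac{d\lambda}\lambda .
\label{weight}
\ee
Here $|f|\le M\lambda$ and $\int f^2d\omega\le C(1+\log_+\lambda)$. Consequently
\be
G(u^2W)\le CW,\qquad
G\left(u^2W\one_{\tau>L\tau(X)}\right)(X)\le\vartheta(L)W(X),
\label{E3}
\ee
where $\vartheta(L)\to0$ as $L\to\infty$. Where $\tau|u|<\epsilon$ one has
$|f|\le\epsilon\lambda$. Choosing first $L$ large and then $\epsilon$ small, we obtain for
every admissible $W$
\be
G\left(6u^2W\one_{K\setminus N}\right)\le\frac12W,\qquad
N=\{X\in K:\tau|u|\ge\epsilon\}.
\label{E4}
\ee
We fix this $\epsilon$ and call $N$ the {\em core} of $u$.

\subsection{Scaling limits}
Let $A_k$ be frames with $\|A_k\|\to0$, and put $u_k=u_{A_k}$. By (\ref{E1}) a subsequence
converges locally uniformly in $K$. We call its limit $U$ a scaling limit. Since $u$ is
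bounded below, $U\ge0$. The function $\tau U$ is bounded and Lipschitz, and $U$ satisfies
(\ref{E2})--(\ref{E4}) with its own core. By weak lower semicontinuity it satisfies
(\ref{flux}) for $X\in K$. Since $b_{A_k}\to0$, estimate (\ref{E3}) with $W=1/\tau$ gives
\be
U=G(2U^3).
\label{Ueq}
\ee

For $\Phi\in C_c^\infty({\bf R}^4\setminus\{0\})$ and large $k$, Green's formula reads
\be
\int_K\left(u_kP\Phi-2u_k^3\Phi\right)d^4X
=2\int_0^\infty\!\!\int_{S^2}\Phi(-\lambda\ell_\omega)\,
\rd_\lambda\!\left(\lambda u_k(-\lambda\ell_\omega)\right)\lambda\,d\omega\,d\lambda .
\label{green}
\ee
The square of the right side is at most a constant times the flux of $u$ through
$\rd K\cap A_k({\rm supp}\,\Phi)$. This set shrinks to the origin and
${\cal F}(0)<\infty$, so the right side tends to zero. By (\ref{E1}) and (\ref{E2}),
\[
r^2\int_{S^2}|u_k|^{7/2}d\omega\le C(pq)^{-3/4}\left(1+\log_+\frac rp\right).
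\]
Thus $u_k$ is bounded in $L^{7/2}$ on compact subsets of $\Kb\setminus\{0\}$, and we may
pass to the limit on the left of (\ref{green}). The result is
\be
\int_K\left(UP\Phi-2U^3\Phi\right)d^4X=0,\qquad
\Phi\in C_c^\infty({\bf R}^4\setminus\{0\}).
\label{norad}
\ee
This expresses the absence of radiation through $\rd K$. Each $U_A$ is again a scaling
limit, so all these properties hold in every frame.

\subsection{The core of a scaling limit}
We show that the core of $U$ lies in a cone $\{r\le\theta|t|\}$ with $\theta<1$. Define
\[
m(p,q)=\frac r{4\pi}\int_{S^2}U\,d\omega,\qquad
F(p,q)=\frac r{2\pi}\int_{S^2}U^3\,d\omega,
\]
and let $\nu(p,q)$ be the maximum of $\tau U$ on the same sphere. The spherical average of
(\ref{Ueq}) is d'Alembert's formula, and (\ref{E1}) and (\ref{E2}) bound its integrand:
\be
m(p,q)=\frac14\int_p^q\!dp'\!\int_q^\infty\!dq'\,F(p',q'),\qquad
0\le F\le C\nu\,\frac{1+\log(q/p)}{q\sqrt{pq}} .
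\label{dal}
\ee
Take $\Phi=\Psi(p,q)/r$ in (\ref{norad}), with $\Psi$ supported in $r>0$. Integration by
parts gives $\int m(0,q)\Psi_q(0,q)\,dq=0$. Hence $m(0,q)$ is independent of $q$.

Suppose that $X_0$ is in the core. The Lipschitz bound and $F\ge0$ give $m(0,1)\ge c$, so
$m(0,q)\ge c$ for all $q$. The function multiplying $\nu$ in (\ref{dal}) is homogeneous of
degree $-2$ and is integrable over $\{0<p'<1<q'\}$. There are therefore constants
$\epsilon_1>0$ and $L$ such that, for every $q$, one has $\nu\ge\epsilon_1$ somewhere in
$\{q/L\le p'\le q\le q'\le Lq\}$. These constants are the same in every frame. Thus, if a
ray from the origin meets the core, {\em every} point of that ray lies within a fixed
invariant distance of a point where $\tau U\ge\epsilon_1$.

Now suppose that the core contains points with $q/p\to\infty$. Apply the last statement
to the points of their rays at which $p=1$. Since $\log p$ and $\log q$ are Lipschitz for
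the invariant metric, we obtain a sequence of points with $\tau U\ge\epsilon_1$,
$q\to\infty$ and, after passing to a subsequence, $p\to p_*>0$. Dilate $U$ so that
$p_*=1$, and move each point slightly along its ray to make $p=1$. This gives
\[
\tau U\ge\epsilon_1/2\quad\mbox{at }X_0-\lambda_i\ell_{\omega_i},\qquad
\lambda_i\to\infty .
\]

On the light cone of $X_0$ one has $f=\lambda(1+2\lambda)^{-1/2}\tau U$, and the sphere of
given $\lambda$ is a round sphere of radius at most $\sqrt\lambda$ in the invariant
metric. Hence $f(\lambda_i,\omega)\ge c\sqrt{\lambda_i}$ on a cap of solid angle
$c/\lambda_i$. For a fixed large $L'$ we also have
$f(\lambda_i/L',\omega)\le M\sqrt{\lambda_i/L'}\le\frac c2\sqrt{\lambda_i}$. By the
Cauchy-Schwarz inequality, the interval $[\lambda_i/L',\lambda_i]$ contributes at least
$c^3/(4\log L')$ to the flux. Infinitely many of these intervals are disjoint, which
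contradicts (\ref{flux}).

\subsection{Reduction to the Euclidean Fubini solution}
Since the core lies in a narrower cone, appendix \ref{regularity} applies. It shows that
$U$ is real analytic on $\Kb\setminus\{0\}$, up to the boundary, and that
\be
|\rd^\alpha U|\le C_\alpha|t|^{-1-|\alpha|}.
\label{typeI}
\ee
The function $\zeta=r(U+X\cdot\rd U)$ measures the failure of dilatation invariance. By
(\ref{norad}) and Green's formula it vanishes at $p=0$. It satisfies the linearized
equation
\be
4\rd_p\rd_q\zeta=r^{-2}\Delta_{S^2}\zeta+6U^2\zeta .
\label{transport}
\ee
Let $k\ge1$ and suppose that $\rd_p^i\zeta=0$ at $p=0$ for all $i<k$. Applying
$\rd_p^{k-1}$ to (\ref{transport}) shows that $\rd_p^k\zeta$ is independent of $q$ at
$p=0$. It is $O(q^{-k})$ by (\ref{typeI}), so it vanishes. Thus $\zeta$ vanishes to
infinite order on the cone, and analyticity gives $\zeta\equiv0$.

It follows that $U=w(x/|t|)/|t|$, where $w\ge0$ is smooth on the closed unit ball and
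\be
-{\cal L}w+2w=2w^3 .
\label{yamabe}
\ee
The operator ${\cal L}$ is the Laplacian of the unit sphere $S^4\subset{\bf R}^5$, acting
on functions of the first three coordinates. So (\ref{yamabe}) is the Euclidean critical
theory on $S^4$. By the maximum principle either $w=0$ or $w>0$. By Obata's theorem
\cite{Obata} the smooth positive solutions on $S^4$ are
$w(Y)=(n^0+\vec n\cdot Y)^{-1}$, with $\vec n\in{\bf R}^5$ and $(n^0)^2-|\vec n|^2=1$. (See
\cite{MS} for the related uniqueness theorem on hyperbolic space.) Our $w$ does not depend
on the last two coordinates, so $\vec n\in{\bf R}^3$. Hence every scaling limit is $0$ or
some $u_n$.

\section{Fubini vacua as the universal de Sitter attractor}\label{attractor}
In this section we prove the main result. Section \ref{rigid} still allows several Fubini
vacua to be present at once, with relative boosts that grow without bound. This is what
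happens at a characteristic point in one dimension, where neighbouring solitons have
opposite signs \cite{MZchar}. We first show that it cannot happen here.

\subsection{The boosts stay bounded}\label{boosts}
We claim that the core $N$ of $u$ itself lies in a cone $\{r\le\theta|t|\}$ with
$\theta<1$.

Let $X_k\in N$ tend to the origin, and use the frames $A_{X_k}$. Any scaling limit has
$U(X_0)\ge\epsilon$, so it is $u_n$ with $n^0\le1/\epsilon$. For such $n$ one has
$\ell_\omega\cdot\rd u_n(X_0)\ge\epsilon^3/2$. The first derivatives at $X_0$ converge as
well, by the last paragraph of appendix \ref{bounds}. Returning to the original frame,
and using (\ref{E1}) for the upper bound, we find $t_1\in(0,1)$ such that
\be
c\,\frac{\ell_\omega\cdot X}{\tau^3}\le\ell_\omega\cdot\rd u(X)\le
C\,\frac{\ell_\omega\cdot X}{\tau^3}
\quad\mbox{on }N_1=N\cap\{t>-t_1\},\mbox{ for all }\omega .
\label{timelike}
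\ee
So the gradient of $u$ is timelike on $N_1$. We must make this uniform. The positivity of
$G$ will carry a bound from an intermediate time interval up to the singularity, and two
auxiliary functions will absorb the contribution from outside the core.

Put $V=6u^2$. Choose $C_0>0$ such that $|b|\le C_0$ and $2|\rd b|\le C_0$. The first
function is
\be
Q=C_0+G(2|u|^3),\qquad |u|\le Q\le C/\tau\quad(t\ge-2),
\ee
where the upper bound follows from (\ref{E3}). Since
$\ell_\omega\cdot X\ge p\ge\tau^2/(2|t|)$, we can decrease $t_1$ so that
\be
\ell_\omega\cdot\rd u\ge2Q\quad\mbox{on }N_1 .
\label{twoQ}
\ee
The second function is the solution of
\be
h=2C_0+G\left(V\one_{K\setminus N_1}h\right).
\ee
It is obtained by iteration, and is positive and bounded on each set $K\cap\{t\le-s\}$,
$s>0$. In particular $Vh$ is bounded on $N\setminus N_1$, so
$h\le C+G(V\one_{K\setminus N}h)$. Apply (\ref{E4}) with $W=\tau^{-1/2}$ to the supremum of
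$h/W$ over $-2\le t\le-s$. This gives
\be
h\le C\tau^{-1/2}\quad(t\ge-2).
\ee
On $N$ we have $Q\ge\epsilon/\tau$. We can therefore choose $t_2\in(0,t_1)$ such that
\be
h\le\frac23Q\quad\mbox{on }N_2=N\cap\{t>-t_2\}.
\label{hQ}
\ee
Finally choose $\delta\in(0,1)$ such that $\delta|u_t|\le C_0$ for $t\le-t_2$.

Fix $\omega$ and define
\be
J=\ell_\omega\cdot\rd u-\delta u_t,\qquad Z=J+h-Q .
\ee
Differentiating (\ref{kirchhoff}) gives $J\ge-C_0+G(VJ)$. Since $2|u|^3\le VQ/3$, we get
\be
Z\ge G(VI),\qquad I=J+\one_{K\setminus N_1}h-\frac13Q .
\ee
There are three regions to consider.
\begin{itemize}
\item On $K\setminus N_1$ we have $I\ge Z$, because $Q>0$.
\item On $N_1\setminus N_2$ we have $J\ge Q$ by (\ref{twoQ}) and the choice of $\delta$, so
$I\ge0$.
\item On $N_2$ we have $I\ge Z$ by (\ref{hQ}).
\end{itemize}
Thus $Z_-=\max(-Z,0)$ satisfies $Z_-\le G(VZ_-)$. On $K\cap\{t\le-s\}$ both $V$ and $Z$ are
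bounded, and $V=0$ for $t\le-2$. Gronwall's inequality gives $Z\ge0$.

In particular $J\ge Q-h\ge0$ on $N_2$, for every $\omega$. At a point $X\in N_2$ choose
$\omega$ so that $\ell_\omega\cdot X=p$. Averaging (\ref{timelike}) over $\pm\omega$ gives
$u_t\ge c|t|/\tau^3$, and so
\be
C\,\frac p{\tau^3}\ge\ell_\omega\cdot\rd u\ge\delta u_t\ge\delta c\,\frac{|t|}{\tau^3}.
\ee
Hence $p/|t|$ is bounded below on $N_2$. On $N\setminus N_2$ the field is bounded and
$|t|\le2$, so $\tau$ and $p/|t|$ are bounded below there too. This proves the claim.

\subsection{The blow-up surface}
By appendix \ref{regularity}, $u$ now satisfies (\ref{typeI}). The family
$u^\rho(X)=\rho u(\rho X)$ is therefore precompact in $C^\infty$ on compact subsets of
$\Kb\setminus\{0\}$. Its limits as $\rho\to0$ are $0$ or some $u_n$. Let
$\bar u(t)=\max_{r\le|t|}|u|$. The continuous function $|t|\bar u(t)$ has all its limit
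values in $\{0\}\cup[1,\infty)$. So either it tends to zero, or no limit of $u^\rho$
vanishes.

The first alternative is impossible. Indeed (\ref{kirchhoff}) gives
$\bar u(t)\le C+2\int_{-2}^t|t'|\bar u^3dt'$. If $|t|\bar u\le1/4$ at late times,
Gronwall's inequality gives $\bar u\le C|t|^{-1/8}$. The same integral inequality then
shows that $u$ is bounded, contrary to $0\in\Sigma$.

Take a limit $u_n$ and make a Lorentz transformation so that $u_n=1/|t|$. We can now use
the monotonicity argument of Caffarelli and Friedman \cite{CF}. Fix $\kappa\in(0,1)$, and
let $\xi=(\kappa,\vec\xi\,)$ with $|\vec\xi\,|\le1$. For suitable small $\rho$, the Cauchy
data of $\xi\cdot\rd u^\rho$ on $\{t=-1,\ r\le1\}$ are as close as we wish in $C^1$ to the
constants $(\kappa,2\kappa)$. Since the origin is a first point, the same holds on a
slightly larger ball. The domain of dependence ${\cal D}$ of that ball contains a
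neighbourhood of the origin. The free wave with these data is positive on ${\cal D}$, and
$\xi\cdot\rd u^\rho$ solves a linear wave equation with source
$6(u^\rho)^2\,\xi\cdot\rd u^\rho$. The positivity of $G$ gives
\be
\xi\cdot\rd u^\rho>0\quad\mbox{on }\Omega\cap{\cal D},
\label{mono}
\ee
where $\Omega$ is written in the rescaled coordinates.

Let $X\in\Omega$, and let the segment $X_s=X-s\xi$, $s\ge0$, stay close to the origin.
Suppose that it first leaves $\Omega$ at $s=s_*$. For $Y\in I^-(X_{s_*})$ with
$t\ge-1/2$, the segment from $Y$ to $Y+s_*\xi\in I^-(X)$ lies in $\Omega\cap{\cal D}$. So
(\ref{mono}) bounds $u^\rho(Y)$ above, and $u^\rho_t>0$ bounds it below. The rest of the
past of $X_{s_*}$ stays in a compact subset of $\Omega$. The field is then bounded in the
past of a point of $\Sigma$, which is impossible.

Writing $\Sigma$ near the origin as a graph $t=T(x)$, we conclude that
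$|T(x)-T(x')|\le\kappa|x-x'|$ for small $x,x'$. Since $\kappa$ is arbitrary, $\Sigma$ is
strictly differentiable at the origin with normal $n$. This determines $n$, so the limit of
$u^\rho$ is unique and (\ref{main}) holds. It also shows that, for a first point $z$,
\be
J^+(z)\setminus\{z\}\subset I^+(\Sigma).
\label{future}
\ee
Now $\Sigma$ is achronal, and each of its points has a first point in its causal past.
By (\ref{future}) each of its points is a first point. Hence $\Sigma$ is strictly
differentiable everywhere, and it is a $C^1$ spacelike hypersurface.

For smoothness we use Theorem 1.2 of \cite{KL}. It states in particular that smooth data
on $\{t=-1,\ r<6\}$, sufficiently close in one fixed Sobolev norm to those of $1/|t|$,
produce a solution whose blow-up surface over a neighbourhood of $x=0$ is a smooth
spacelike graph. By (\ref{main}), for small $\rho$ the data of $u^\rho$ on a ball of radius
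slightly larger than $1$ have an extension of this kind. The two solutions agree in the
domain of dependence of that ball, so $\Sigma$ is smooth near $z$. This completes the proof
of the main result.

\subsection{The cosmological constant and the entropy}
Let $z\in\Sigma$. A dilatation by $\rho$ pulls $\hat g$ back to $H^{-2}(u^\rho)^2\eta$. By
(\ref{main}) this converges smoothly to the de~Sitter metric $H^{-2}u_n^2\eta$. Therefore
\be
\hat R_{ab}-\frac12\hat R\,\hat g_{ab}+\frac32g\,\hat g_{ab}\longrightarrow0
\qquad\mbox{as }X\to z\mbox{ in }J^-(z),
\label{einstein}
\ee
together with all covariant derivatives, in the orthonormal frame $Hu^{-1}\rd_\mu$.

The point $z$ lies in the infinite future of $\hat g$. Near $z$ we have
$c\le|t|u\le C$ on $\Kb$, so the affine parameter $\int u^2dt$ of a null geodesic ending at
$z$ diverges. A timelike geodesic with Minkowski Lorentz factor $\Gamma$ obeys
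$d(u^2\Gamma^2)/dt=2uu_t=O(|t|^{-3})$. Thus $\Gamma$ is bounded, and the proper time
$H^{-1}\int u\,dt/\Gamma$ diverges.

The event horizon of an observer ending at $z$ is $\rd K$. Its cross-sections have area
$H^{-2}\int f_0^2\,d\omega$, which tends to
$H^{-2}\int(n\cdot\ell_\omega)^{-2}d\omega=4\pi/H^2$. In units $8\pi G_N=1$, the horizon
entropy \cite{GH} therefore has the limit
\be
\frac{\rm Area}{4G_N}\longrightarrow\frac{8\pi^2}{H^2}
=\frac{16\pi^2}g=\frac{24\pi^2}\Lambda .
\label{entropy}
\ee
The same value is approached monotonically by $12\pi{\cal E}/H^2$, with ${\cal E}$ centred
at $z$. Indeed ${\cal E}$ is nonincreasing for $t\ge-1$ by (\ref{lyap}). By (\ref{yamabe})
its limit is $\frac12\int_{|y|<1}w^4=\frac1{4\pi}\int_{S^4}w^4=2\pi/3$.

As an example let ${\cal M}={\bf R}\times S$ with the product metric, where $S$ is a closed
connected flat or hyperbolic three-manifold. Suppose that $\phi>0$ on $\Omega$ and that
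$\int_S\phi_t\ge0$ initially. The spatial mean satisfies
$\langle\phi\rangle''\ge g\langle\phi\rangle^3$, so the solution cannot be global. Then
$\Sigma$ is a graph over all of $S$, and every future-inextendible causal curve in $\Omega$
ends on it. Hence $(\Omega,\hat g)$ is future causally geodesically complete, and
(\ref{einstein}) and (\ref{entropy}) hold for every observer.

\section{Fubini vacua as the threshold of blow-up}\label{threshold}
In this section we solve (\ref{nlw}) in Minkowski space-time with data $\mu(v_0,v_1)$ at
$t=0$, where $\mu>0$. We assume that $(v_0,v_1)$ is smooth, compactly supported and
nonzero, and that its free evolution $v$ is nonnegative for $t\ge0$. An example is
$v_0=0$, $v_1\ge0$. Call the solution $u_{(\mu)}$. We prove the following.

\medskip
{\em There is $\mu_*\in(0,\infty)$ with these properties. For $\mu<\mu_*$ the solution is
global to the future and is $O\left((t^2-r^2)^{-1}\right)$ as $t-r\to\infty$. For
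$\mu>\mu_*$ it blows up in finite time, and the main result applies. For $\mu=\mu_*$ it is
global to the future, and for some future unit vector $n$
\be
u_{(\mu_*)}(t,x)=\frac{1+o(1)}{n^0t-\vec n\cdot x}
\qquad\mbox{uniformly as }t-r\to\infty .
\label{critical}
\ee}

Bizo\'n and Zengino\u{g}lu \cite{BZ} conjectured such a threshold for radial data, with a
rate of convergence which we do not prove. It was studied near the solution $1/t$ in
\cite{DZ,BD}, and for an explicit two-parameter family in \cite{DN}.

The positivity of $G$ gives, on the common domain of existence,
\be
u_{(\mu)}\ge\mu v\ge0,\qquad u_{(\mu')}\ge\frac{\mu'}\mu\,u_{(\mu)}\quad(\mu'>\mu).
\label{compare}
\ee
If $u\ge0$ is a global solution and $0\le\chi\in C_c^\infty(\{t>0\})$, then
$2\int u^3\chi^3=\int uP(\chi^3)\le C\int u\chi$. By H\"older's inequality,
\be
\int u^3\chi^3\,d^4X\le C_\chi ,
\label{L3}
\ee
with a constant independent of $u$.

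As in \cite{Chr}, embed Minkowski space-time in ${\cal M}={\bf R}\times S^3$. Its future
half is $I^-(i^+)\cap J^+(S)$, where $i^+$ is future timelike infinity. A flat chart
centred at $i^+$ is given by $X'=X/(X\cdot X)$, and the field in that chart is
$(t^2-r^2)u$. Consider the set of $\mu$ for which $i^+\in\Omega$. By continuous dependence
it is open and contains all small $\mu$. By (\ref{compare}) and appendix
\ref{development} it is an interval, and by (\ref{compare}) and (\ref{L3}) it is bounded.
Call it $(0,\mu_*)$. For $\mu<\mu_*$, smoothness at $i^+$ gives the stated decay.

For $\mu\ge\mu_*$ there is a first point $z\in J^-(i^+)$, and the field is nonnegative in
its past. If $z\ne i^+$, then (\ref{future}) shows that $\Sigma$ meets $I^-(i^+)$, so the
solution blows up in finite Minkowski time. In that case (\ref{main}) gives
$\int u^3dt=\infty$ on every vertical line ending on $\Sigma$. For $\mu=\mu_*$ this
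contradicts (\ref{L3}), by Fatou's lemma as $\mu\uparrow\mu_*$. Hence $z=i^+$ when
$\mu=\mu_*$, and (\ref{main}) in the chart $X'$ is (\ref{critical}).

Suppose that $z=i^+$ also for some $\mu>\mu_*$, with normal $n'$. Then (\ref{compare})
gives $u_{n'}\ge(\mu/\mu_*)u_n$ on $K$. At the point $-n$ this reads
$1/|n\cdot n'|\ge\mu/\mu_*>1$, which is impossible for unit timelike vectors. So every
solution with $\mu>\mu_*$ blows up in finite time.

\section{Conclusion}\label{conclusion}
The de~Sitter description of the Fubini vacuum extends to every positive solution of the
four-dimensional critical theory, at every point where the solution diverges. The blow-up
surface is a smooth spacelike future infinity of the metric $\phi^2\gamma$. Each observer
who ends on it sees the geometry approach de~Sitter space, with cosmological constant
$3g/2$ and horizon entropy $16\pi^2/g$. These values do not depend on the data or on a
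cutoff. In Minkowski space-time, a Fubini vacuum also governs the threshold between
dispersion and blow-up for the data of section \ref{threshold}.

The results are classical. The proof uses the positivity of the retarded Green function
and the exact flux identity on a conformally flat background. We have not treated higher
dimensions or backgrounds with Weyl curvature.

\appendix
\section{The scale-invariant bounds}\label{bounds}
Here we derive (\ref{E1}) and (\ref{E2}) from (\ref{flux}). All constants are independent
of the frame. We begin by averaging the flux over the tip of the cone, an idea from
\cite{MZrate}. Let ${\cal Q}\subset K$ be compact. For small $\lambda_0$, the points
$X=Y+\lambda\ell_\omega$ with $Y\in{\cal Q}$ and $\lambda\le\lambda_0$ stay in a compact
subset of $K$. Integrating (\ref{flux}) over that subset gives
\[
\int_{\cal Q}d^4Y\int_0^{\lambda_0}\!\!\int_{S^2}
\left(u_A(Y)-\lambda\ell_\omega\cdot\rd u_A(Y)\right)^2\lambda\,d\omega\,d\lambda\le C .
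\]
The inner integral is a positive definite quadratic form in $(u_A,\rd u_A)$. Hence
\be
\int_{\cal Q}\left(u_A^2+|\rd u_A|^2\right)d^4Y\le C_{\cal Q}.
\label{H1}
\ee
By the Sobolev and trace inequalities in four dimensions, $u_A$ is locally bounded in
$L^4$, and in $L^3$ on compact pieces of smooth hypersurfaces in $K$.

{\em The amplitude.} Let $M_X$ be the supremum of $\tau|u|$ on $J^-(X)$. We claim that
\be
\tau|u|(X)\le C+\frac12M_X .
\label{half}
\ee
We may assume $|t(X)|<1/3$. In the frame $A=A_X$ the source $j$ then vanishes within
distance $1/2$ of $X_0$. Split the integral (\ref{kirchhoff}) at $X_0$ into short,
intermediate and long distances.

For short distances consider the sets $\{-2\rho<t+1<-\rho,\ r<4\rho\}$ with $\rho=2^{-k}$,
$k\ge4$. They are disjoint. Given $\epsilon'>0$, one of them with $k\le k_0(\epsilon')$ has
$\int(|\rd u_A|^2+u_A^4)\le\epsilon'$. For this $\rho$, the solution
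$\tilde u(Y)=\rho\,u_A(X_0+\rho Y)$ satisfies
$\int_{r<4}(|\rd\tilde u|^2+\tilde u^4)\,d^3x\le\epsilon'$ at some time $t_0\in[-2,-1]$.
For $t_0\le t\le0$ define
\[
e(t)^2=\int_{r<4-(t-t_0)}\left(|\rd\tilde u|^2+\tilde u^2\right)d^3x .
\]
The energy inequality and the embedding $H^1\subset L^6$ give $e'\le C(e+e^3)$. We fix
$\epsilon'$ so small that $e\le1$ up to $t=0$. The energy identity on the past cone of the
origin then bounds $\psi(x)=\tilde u(-r,x)$ in $H^1(\{r<1\})$. As in J\"orgens' argument
\cite{Jorgens}, the range $\lambda\le\rho$ contributes at most
\[
\frac1{2\pi\rho}\int_{r<1}\frac{|\psi|^3}r\,d^3x
\le\frac C\rho\,\|\psi\|_{L^6}^3\le C\,2^{k_0}.
\]

The range $2^{-k_0}\le\lambda\le L$ contributes at most $C_L$, by the trace bound. That
bound also gives $\lambda_1\in[1/2,1]$ with $\|f(\lambda_1)\|_{L^2(S^2)}\le C$. By
(\ref{flux}),
\be
\|f(\lambda)\|_{L^2(S^2)}\le C+\sqrt{E_0\log(\lambda/\lambda_1)},\qquad\lambda\ge1 .
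\label{log}
\ee
The range $\lambda>L$ therefore contributes at most
$CM_X\int_L^\infty(1+\log\lambda)\lambda^{-3/2}d\lambda$. A large $L$ gives (\ref{half}).

The supremum of $\tau|u|$ on $K\cap\{t\le-s\}$ is finite, and (\ref{half}) bounds it
independently of $s$. Thus $\tau|u|$ is bounded. Inequality (\ref{log}), together with this
bound for $\lambda\le1$, gives (\ref{E2}) at $p=1$. A dilatation gives it for all $p$. In
particular (\ref{E3}) is now available, since its proof used no derivative bound.

{\em The gradient.} Let $M'_X$ be the supremum of $|\rd u_{A_Y}(X_0)|$ over $Y\in J^-(X)$.
Put $A=A_X$, $V=6u_A^2$ and $\varphi=\xi\cdot\rd u_A$, where $|\xi|=1$. On $D=J^-(X_0)$ we
have $\|A_Y^{-1}\|=1/p(Y)\le1$, so $|\varphi|\le M'_X/\tau$ there. Moreover
\[
\varphi=\xi\cdot\rd b_A+G(V\varphi),\qquad |\rd b_A|\le C\|A\|^2 .
\]
Insert this equation into itself. Cut off the outer integral at $\tau=L_1$ and the inner
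one at $\tau=L_1L_2$, and estimate both remainders by (\ref{E3}). The result is
\be
\left|\varphi(X_0)-\int_D{\cal K}\varphi\,d^4Y\right|\le
C_{L_1}\|A\|^2+\left(6\vartheta(L_1)+C_{L_1}\vartheta(L_2)\right)M'_X ,
\label{twice}
\ee
where
\[
\int_D{\cal K}\varphi\,d^4Y=
G\left(V\one_{\tau\le L_1}G\left(V\one_{\tau\le L_1L_2}\varphi\right)\right)(X_0).
\]
The potential $V$ is bounded on $D$. By positivity and the formula for $G^2$ in
(\ref{Gfacts}), ${\cal K}$ is a bounded function supported in the compact set
$D\cap\{\tau\le L_1L_2\}$. For the same reason it depends continuously on $V$ in the
supremum norm on that set.

Choose $L_1$ and then $L_2$ large, and use (\ref{H1}). For $|t(X)|\le2$ this gives
$|\rd u_A(X_0)|\le C+M'_X/2$. The supremum of $M'_X$ on $\{t\le-s\}$ is finite, so
(\ref{E1}) follows as before.

Finally suppose that $\|A_k\|\to0$ and that $u_k$ tends locally uniformly to a vacuum
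$u_n$. Then $\rd u_k\to\rd u_n$ weakly, and the kernels ${\cal K}$ converge uniformly.
Inequality (\ref{twice}) also holds for $u_n$, without its first term on the right. Letting
$k$, $L_2$ and $L_1$ tend to infinity in this order gives
$\rd u_k(X_0)\to\rd u_n(X_0)$.

\section{Regularity up to the light cone}\label{regularity}
In this appendix $u$ is either the solution of section \ref{rigid} or a scaling limit; in
the second case $b=j=0$. We assume that its core lies in $\{r\le\theta|t|\}$, $\theta<1$.
We prove (\ref{typeI}) for $u$, and analyticity when $j=0$.

On the core $|u|\le C/|t|$. By (\ref{kirchhoff}) and (\ref{Gfacts}),
\[
|u|\le\frac C{|t|}+G\left(2u^2\one_{K\setminus N}|u|\right).
\]
Iterate this inequality, using (\ref{E4}) with $W=(\tau|t|)^{-1/2}\ge1/|t|$ for the series
and with $W=1/\tau$ for the remainder. We obtain $|u|\le C(\tau|t|)^{-1/2}$. At the point
$X-\lambda\ell_\omega$ one has $\tau^2\ge2\lambda(|t|+\omega\cdot x)$, where $X=(t,x)$.
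Hence
\be
G(|u|^3)(X)\le C\int_{S^2}\frac{d\omega}{(|t|+\omega\cdot x)^{3/4}}
\int_0^\infty\frac{\lambda^{1/4}\,d\lambda}{(|t|+\lambda)^{3/2}}\le\frac C{|t|},
\ee
and so $|u|\le C/|t|$ throughout $K$.

Write $\|\cdot\|_t$ for the $L^2$ norm on $\{r<|t|\}$ at time $t$. The energy inequality in
the cone gives
\be
\|\rd\rd_x^\alpha u\|_t\le\int_{-\infty}^t\|\rd_x^\alpha(2u^3+j)\|_{t'}\,dt' .
\label{energy}
\ee
Suppose that $\|\rd_x^\alpha u\|_t\le C|t|^{1/2-|\alpha|}$ for $|\alpha|\le k$, as is true
for $k=0$. The product estimate $\|u^3\|_{H^k}\le C\|u\|_{L^\infty}^2\|u\|_{H^k}$, scaled
from the unit ball, gives $\|\rd_x^\alpha u^3\|_t\le C|t|^{-3/2-|\alpha|}$. Then
(\ref{energy}) gives the bound for $k+1$, and the corresponding bound on $u_t$. Sobolev's
inequality and the wave equation yield (\ref{typeI}).

Now let $j=0$, and put
\[
a_k=\frac1{k!}\sup_{|\xi|=1}\ \sup_K\,|t|^{k+1}\left|(\xi\cdot\rd)^ku\right|<\infty .
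\]
Differentiating $u=G(2u^3)$ and using (\ref{Gfacts}), we get
\be
a_k\le\frac2{(k+1)(k+2)}\sum_{k_1+k_2+k_3=k}a_{k_1}a_{k_2}a_{k_3}.
\ee
For large $k$ the term $3a_0^2a_k$ of the sum can be absorbed on the left. Suppose that
$a_i\le a_0R^i(i+1)^{-2}$ for all $i<k$. Then the other terms add up to at most
$Ca_0^3R^k(k+1)^{-2}$, with an absolute constant $C$. So the same bound holds for $a_k$,
once $k$ exceeds a number depending only on $a_0$. We choose $R$ to cover the smaller
values of $k$. Thus $a_k\le a_0R^k$ for all $k$. By polarization the mixed derivatives obey
bounds of the same form, and $u$ is real analytic up to $\rd K\setminus\{0\}$.

\section{General properties of the maximal development}\label{development}
We recall the standard facts used above. By finite speed of propagation,
$J^+(S)\setminus\Omega$ is a closed future set. Its boundary $\Sigma$ is an achronal
Lipschitz hypersurface. On compact subsets of $\Omega$ the solution persists under small
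smooth changes of the data and depends continuously on them.

Let $z'\in J^+(S)\setminus\Omega$. The set $J^-(z')\cap J^+(S)\setminus\Omega$ is compact
by global hyperbolicity. A point of this set at which a time function is smallest is a
first point.

It remains to show that the field is unbounded in the past of a first point; the same then
holds for every point of $\Sigma$. Suppose that $u$ is bounded in $K$. Differentiating
(\ref{kirchhoff}) and applying Gronwall's inequality bounds its derivatives, one order at
a time. So $u|_K$ extends to a smooth function $\hat u$ on ${\bf R}^4$. The error
$P\hat u-2\hat u^3$ vanishes on $\Kb\cap\{t\ge-1\}$, and the Cauchy data of $u-\hat u$
vanish on $\{t=-1,\ r\le1\}$. On the larger cone $\{-1\le t\le s-r\}$ and on its base, these
quantities tend to zero in every $C^k$ norm as $s\downarrow0$. For small $s$ the Picard
iteration for $u-\hat u$ converges on that cone. The origin then belongs to $\Omega$, a
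contradiction.

\end{document}
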